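\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\VV}{\mathcal V}
\newcommand{\e}{\mathrm e}
\newcommand{\D}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hypo}[thm]{Hypothesis}

\title[Eyring--Kramers law for Kawasaki dynamics]{Eyring--Kramers law for Kawasaki dynamics with a Kac interaction at fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

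\begin{document}

\begin{abstract}
We study an exclusion process on the discrete torus, in any dimension, with non-gradient jump rates and a mean field interaction. The temperature and the density are fixed and the number of sites tends to infinity. We obtain sharp asymptotics for all the exponentially small eigenvalues and for the transition times. The free energy may have manifolds of critical points, and its critical values may coincide in any way. In the translation invariant case this gives Langer's nucleation rate, with a kinetic prefactor determined by the Green--Kubo conductivity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $\T_N=(N^{-1}\Z/\Z)^d$ be the discrete torus with $n=N^d$ sites, seen as a subset of $\T=\R^d/\Z^d$. Fix a rational density $m\in(0,1)$ and let $\Omega_N$ be the set of $\eta\in\{0,1\}^{\T_N}$ with $mn$ particles. We let $N\to\infty$ along the values for which $mn$ is an integer. Consider the Gibbs weight
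\[
\e^{nU(\hat\eta)},\qquad \hat\eta=\frac1n\sum_x\eta_x\delta_x,
\]
where
\begin{equation}\label{kac}
U(\rho)=\tfrac12\langle \rho,J*\rho\rangle-\langle V,\rho\rangle
\end{equation}
for a smooth even Kac potential $J$ and an external potential $V$. The temperature is absorbed in $J$ and $V$. Under the Kawasaki dynamics, particles jump to empty neighboring sites at rates which are reversible for this weight. This is a standard microscopic model of phase segregation with a conserved order parameter \cite{GL,GLM}. When its free energy has several local minima, it stays near each of them for a time which is exponentially large in $n$. The basic example is a supersaturated vapor, which must create a critical droplet in order to condense.

Langer \cite{La} predicted the rate of such a transition. Besides the Arrhenius factor, his formula contains a ratio of determinants, a factor coming from the translations of the droplet, and the growth rate of the unstable mode in the macroscopic equation. Liu, Sprittles and Grafke \cite{LSG} recently derived a formula of this type for fluctuating hydrodynamics by a formal expansion.

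The rigorous study of metastability for Kac interactions goes back to Penrose and Lebowitz \cite{PL}. For the mean field exclusion process on the circle, Asselah and Giacomin \cite{AG} estimated exit times by the Freidlin--Wentzell method, which works on the logarithmic scale. Prefactors are known for non-conservative mean field dynamics, see for instance \cite{BBI,BM}. For conservative dynamics they are known when the temperature tends to zero \cite{BHN,BHS,BD}. To our knowledge, the prefactor for a conservative lattice gas at fixed temperature has remained open, even for the simplest jump rates.

Our goal is to compute it for the model above. There are three difficulties. The order parameter is a whole density profile, whose evolution does not reduce to a finite dimensional Markov chain. Translation invariance produces manifolds of critical points. Finally, general jump rates do not satisfy the gradient condition. The mobility is then given by a homogenization problem, and test functions depending only on the macroscopic profile give the wrong constant.

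The upper bounds will come from gaussian quasimodes, which originate in \cite{BEGK,LM}, to which we add Varadhan's correctors \cite{Va,FUY}. We combine them level by level, as is done for non-generic finite dimensional potentials in \cite{Mi,BLM,No}. For the lower bounds we transport a local equilibrium measure across each saddle, and we bound the cost by the dual homogenization formula. No hydrodynamic limit or dynamical large deviation principle is used.

\subsection{Setting}

A bond is a pair $b=(x,y)$ with $y=x+e_i/N$. We denote by $\eta^b$ the configuration with $\eta_x$ and $\eta_y$ exchanged, and we set
\[
\nabla_bf(\eta)=f(\eta^b)-f(\eta),\qquad \xi_b=\eta_x-\eta_y .
\]
For a vector field $j$ we write $j_b=j_i(x)$. The same notations are used on $\Z^d$, and $\tau_x$ is the shift of configurations.

Fix an integer $s\geq 3d+4$. Let $\HH=H^{-s}(\T)$ with norm $\|\cdot\|$, and let $\HH_0$ be the subspace of distributions of zero mass. Distances are measured in $\HH$.

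\begin{hypo}\label{rates}
The rates $c_b(\eta)$ are positive, translation invariant and of finite range, and $c_b$ does not depend on $\eta_x,\eta_y$. The function $U:\HH\to\R$ is smooth, and its derivatives are bounded on bounded sets.
\end{hypo}

This includes \eqref{kac} with $V\in H^s$, as well as many-body interactions. On the diffusive time scale, the generator is
\[
\mathcal L_Nf=N^2\sum_bc_b\,\e^{\frac n2\nabla_bU(\hat\eta)}\,\nabla_bf .
\]
It is self-adjoint for the unnormalized measure $\mu(\eta)=(2\pi n)^{1/2}\e^{nU(\hat\eta)}$. Since $\|\nabla_b\hat\eta\|\leq C/(nN)$, we have
\[
-\mu(f\mathcal L_Nf)=\big(1+O(N^{-1})\big)\EE(f),
\]
where
\[
\EE(f)=\mu(\Gamma f),\qquad \Gamma f=\frac{N^2}2\sum_bc_b(\nabla_bf)^2 .
\]
We may therefore work with $\EE$.

Let $\chi(\rho)=\rho(1-\rho)$. The Green--Kubo conductivity is the symmetric matrix defined by
\begin{equation}\label{GK}
p\cdot\sigma(\rho)p=\inf_g\frac12\sum_{i=1}^dE_\rho\Big[c_{0,e_i}\Big(p_i\xi_{0,e_i}+\nabla_{0,e_i}\sum_x\tau_xg\Big)^2\Big].
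\end{equation}
Here $E_\rho$ is the Bernoulli expectation on $\Z^d$ and $g$ runs over local functions. We use the following known results.

\begin{thm}\label{homog}
\begin{enumerate}[label=\roman*)]
\item \textup{(\cite{Be})} The matrix $\sigma$ is smooth and positive definite on $(0,1)$.
\item \textup{(\cite[Lemma 2.1]{FUY})} For each $\eps>0$ there is an $\R^d$-valued local function $g$ such that $p\cdot g$ realizes \eqref{GK} up to $\eps|p|^2$, for all $p$ and $\rho$.
\item \textup{(\cite[Section 5]{FUY})} Let $E_{Q,\rho}$ be the uniform expectation over configurations with $\rho|Q|$ particles in a cube $Q\subset\Z^d$, the outside being frozen. For each $\eps>0$, if $Q$ is large enough, then for all $q\in\R^d$ and all $f$,
\[
\frac1{|Q|}E_{Q,\rho}\sum_{b\subset Q}\Big(q_b\xi_b\nabla_bf-\frac{c_b}2(\nabla_bf)^2\Big)\leq \chi(\rho)^2q\cdot\sigma(\rho)^{-1}q+\eps|q|^2 .
\]
This is uniform in the outside configuration and in $\rho$ in a compact subset of $(0,1)$.
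\end{enumerate}
\end{thm}

The conductivity of \cite{FUY} is $2\sigma$. Item iii) is the variational form of their computation of the central limit variance of $\sum_bq_b\xi_b$. See \cite{FGW} for a quantitative theory.

The free energy is defined on $\PP=\{\rho:\T\to[0,1]\,;\,\int\rho=m\}$ by
\[
F(\rho)=\int_\T\big(\rho\log\rho+(1-\rho)\log(1-\rho)\big)-U(\rho).
\]
The set $\PP$ is compact in $\HH$ and $F$ is lower semicontinuous. We put $F=+\infty$ outside $\PP$. A profile $\rho\in\PP$ is \emph{regular} if it belongs to $H^s$ and takes its values in $(0,1)$. A regular profile $\theta$ is \emph{critical} if
\[
F'(\theta)=\log\frac{\theta}{1-\theta}-U'(\theta)
\]
is constant. On the space $L^2_0$ of mean zero functions we set
\[
|u|_\theta^2=\int\frac{u^2}{\chi(\theta)},\qquad H_\theta(u)=|u|_\theta^2-U''(\theta)(u,u).
\]

\begin{hypo}\label{MB}
The critical set is a finite disjoint union of compact connected smooth submanifolds $M$ of $H^s$, without boundary, and $\ker H_\theta=T_\theta M$ for $\theta\in M$.
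\end{hypo}

For \eqref{kac} with any given $J$, this holds with isolated critical points for generic $V\in H^s$, by the Sard--Smale theorem. When $V=0$, manifolds cannot be avoided, since the translates of a critical profile are critical. Both hypotheses are in force throughout the paper.

A critical manifold of index $0$ is called a \emph{minimum}. We denote by $n_0$ the number of minima and suppose that $n_0\geq2$.

Suppose that $H_\theta$ has index one. Diagonalizing it with respect to the $H^{-1}$ norm associated with $-\dv(\sigma(\theta)\nabla)$, we find a unique $\lambda(\theta)>0$ and a pair $(v_\theta,\ell_\theta)$, unique up to sign, such that
\begin{equation}\label{mode}
\ell_\theta=U''(\theta)v_\theta-\frac{v_\theta}{\chi(\theta)},\qquad -\dv\big(\sigma(\theta)\nabla\ell_\theta\big)=\lambda(\theta)v_\theta,\qquad\langle\ell_\theta,v_\theta\rangle=1 .
\end{equation}
Thus $\lambda(\theta)$ is the growth rate of the unstable mode of $\partial_t\rho=\dv(\sigma(\rho)\nabla F'(\rho))$. By elliptic regularity, $v_\theta$ and $\ell_\theta$ belong to $H^s$ and are locally smooth in $\theta$.

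A critical manifold $S$ of index one is called a \emph{saddle} if the sign can be chosen continuously on $S$. We then fix minima $S^+$ and $S^-$ which are connected in $\{F<F(S)\}$ to $\theta+rv_\theta$ and $\theta-rv_\theta$ respectively, for small $r>0$. They exist by Lemma \ref{W}, and any choice will do. We obtain a graph whose vertices are the minima and whose edges are the saddles. The \emph{height} of a critical manifold is the value of $F$ on it.

With respect to $|\cdot|_\theta$, the form $H_\theta$ is the identity plus a trace class operator. Let $\det'H_\theta$ be the product of its non zero eigenvalues, and put
\[
D(\theta)=|{\det}'H_\theta|\int_\T\chi(\theta).
\]
Let $\D\theta$ be the Riemannian volume defined by $|\cdot|_\theta$ on a critical manifold; it is the unit mass on a point. For a minimum $a$ and a saddle $S$ we define
\begin{align*}
w(a)&=\Big(\frac n{2\pi}\Big)^{\frac12\dim a}\e^{-nF(a)}\int_a\frac{\D\theta}{\sqrt{D(\theta)}},\\
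\kappa(S)&=\Big(\frac n{2\pi}\Big)^{\frac12\dim S}\e^{-nF(S)}\int_S\frac{\lambda(\theta)}{2\pi}\frac{\D\theta}{\sqrt{D(\theta)}} .
\end{align*}
Let $\widehat\Lambda_1\leq\dots\leq\widehat\Lambda_{n_0}$ be the eigenvalues of the form
\[
\QQ(u)=\sum_S\kappa(S)(\Delta_Su)^2,\qquad \Delta_Su=u(S^+)-u(S^-),
\]
with respect to $\sum_aw(a)u(a)^2$.

\begin{thm}\label{main}
Let $0=\Lambda_1<\Lambda_2\leq\dots$ be the eigenvalues of $-\mathcal L_N$. Then
\[
\Lambda_j=\big(1+o(1)\big)\widehat\Lambda_j\qquad\text{for }1\leq j\leq n_0 .
\]
These eigenvalues are exponentially small in $n$, while $\Lambda_{n_0+1}\geq\e^{-o(n)}$.
\end{thm}

We also obtain the law of the transition time. Fix a small $\delta>0$. For a minimum $a$, let $B_a=\{\eta\,;\,\dist(\hat\eta,a)<\delta\}$. Let $K_a$ be the union of $\{F\leq F(a)\}\setminus a$ and of the other minima, and let $T_a$ be the first time at which $\dist(\hat\eta,K_a)\leq\delta$. Finally, let $\mathcal S(a)$ be the set of the lowest saddles joining $a$ to a different minimum.

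\begin{thm}\label{exit}
Start the process from $\mu$ conditioned on $B_a$, and set
\[
R_a=\frac1{w(a)}\sum_{S\in\mathcal S(a)}\kappa(S).
\]
Then $R_a\,\mathbb E[T_a]\to1$, and $R_aT_a$ converges in law to an exponential variable of mean one.
\end{thm}

For example, take \eqref{kac} with $V=0$ and $\chi(m)\widehat J(k)<1$ for all $k\in\Z^d\setminus\{0\}$. The homogeneous phase $a=\{m\}$ is then a minimum. Suppose that $\mathcal S(a)$ consists of the orbit of one critical droplet $\theta$, on which translations act freely. Then
\begin{multline*}
R_a=\frac{\lambda(\theta)}{2\pi}\Big(\frac n{2\pi}\Big)^{d/2}\det\Big(\int\frac{\partial_i\theta\,\partial_j\theta}{\chi(\theta)}\Big)^{1/2}\\
\times\bigg(\frac{\chi(m)\prod_{k\neq0}\big(1-\chi(m)\widehat J(k)\big)}{|{\det}'H_\theta|\int\chi(\theta)}\bigg)^{1/2}\e^{-n(F(\theta)-F(m))}.
\end{multline*}
This is Langer's formula. The jump rates enter only through $\lambda(\theta)$.

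These results go beyond the logarithmic estimates of \cite{AG} by giving the prefactor and all the small eigenvalues, in every dimension and without the gradient condition. As in that work, the range of the interaction is proportional to the size of the torus. Short range interactions are not treated here.

\section{Labeling of the free energy wells}\label{landscape}

We first replace $F$ by a smooth function with the same wells. For a large constant $K$ and $y\in m+\HH_0$, define the Moreau envelope
\[
W(y)=\min_{\rho\in\PP}\Big(F(\rho)+\frac K2\|y-\rho\|^2\Big)\leq F(y).
\]
We refer to \cite{Ch} for the Morse lemma and the deformation lemmas in a Hilbert space.

\begin{lem}\label{W}
The minimizer $\rho_y$ is unique and regular, and $y\mapsto\rho_y\in H^s$ is smooth. The function $W$ is smooth and satisfies the Palais--Smale condition. It has the same critical points, critical values, indices and nullities as $F$. Each component of $\{W<\gamma\}$ contains a minimum.

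If $\rho\in\PP$, $F(\rho)<\gamma$, and $\theta$ is a critical profile in the component of $\{W<\gamma\}$ containing $\rho$, then a path in $\{F<\gamma\}$ joins $\rho$ to $\theta$. If $\rho$ is regular, this path can be taken regular and piecewise $C^1$ in $H^s$.
\end{lem}

\begin{proof}
Take $K>2\sup_\PP\|U''\|$. The minimized functional is strictly convex. Since the entropy has infinite slope at $0$ and $1$, the minimizer solves
\[
\log\frac\rho{1-\rho}=U'(\rho)+K\mathsf R(y-\rho)+\text{constant},
\]
where $\mathsf R:\HH\to H^s$ is the Riesz map. It is therefore regular, and it is smooth in $y$ by the implicit function theorem.

We have $\nabla W(y)=K(y-\rho_y)$. This identifies the critical points and, since $\PP$ is compact, gives the Palais--Smale condition. At a critical point,
\begin{equation}\label{hessW}
W''(\theta)(u,u)=\min_{u'\in L^2_0}\big(H_\theta(u')+K\|u-u'\|^2\big).
\end{equation}
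So each eigenvalue $h$ of $H_\theta$ relative to $\|\cdot\|$ is replaced by $Kh/(K+h)$, which has the same sign. By the Palais--Smale condition, $W$ attains its infimum on each component of $\{W<\gamma\}$.

For the last assertion, follow the segment from $\rho$ to $\rho_y$ with $y=\rho$. On it $F\leq F(\rho)$, by convexity of the minimized functional. Continue with the image under $y\mapsto\rho_y$ of a smooth path from $\rho$ to $\theta$ in $\{W<\gamma\}$, and use $F(\rho_y)\leq W(y)$.
\end{proof}

Let $M$ be a minimum or a saddle. For a minimum we put $\ell_\theta=v_\theta=0$. For a saddle, \eqref{mode} shows that $\ell_\theta$ vanishes on $T_\theta M$ and that
\begin{equation}\label{split}
H_\theta(u)=-z^2+H_\theta(u-zv_\theta),\qquad z=\langle\ell_\theta,u\rangle,
\end{equation}
where the last term is non negative. Hence in both cases
\[
\widetilde H_\theta=H_\theta+2\langle\ell_\theta,\cdot\rangle^2
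\]
is non negative with kernel $T_\theta M$. The determinant formula for a rank one perturbation gives $\det'\widetilde H_\theta=|\det'H_\theta|$.

Let $\Pi_\theta u$ be the orthogonal projection in $\HH_0$ of $u-\langle\ell_\theta,u\rangle v_\theta$ onto $T_\theta M$. Then $\Pi_\theta$ is a projection and $\Pi_\theta v_\theta=0$. For $y$ near $M$, the equation $\Pi_\theta(y-\theta)=0$ has a unique solution $\theta(y)\in M$ near $y$. It is smooth in $y$, and $\|y-\theta(y)\|\leq C\dist(y,M)$. Our reaction coordinate is
\[
t(y)=\langle\ell_{\theta(y)},y-\theta(y)\rangle .
\]
It vanishes on $M$, and its differential at $\theta\in M$ is $\ell_\theta$.

We have
\[
2\langle\ell_\theta,u\rangle^2\geq\tfrac32\langle\ell_\theta,u'\rangle^2-C\|u-u'\|^2 .
\]
By \eqref{hessW} and \eqref{split}, the Hessian of $W+t^2$ is therefore positive definite transversally to $M$ if $K$ is large. We fix such a $K$. Near $M$ we then have
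\begin{equation}\label{Wt}
W+t^2\geq F(M)+c\,\dist(\cdot,M)^2 .
\end{equation}
From now on $\delta$ is small. In particular, the $4\delta$-neighborhoods of the critical manifolds are disjoint.

\begin{lem}\label{label}
Two minima of height less than $\gamma$ lie in the same component of $\{W<\gamma\}$ if and only if they are joined in the graph by saddles of height less than $\gamma$. In particular the graph is connected.

Moreover, there exist $\eps_0,t_0>0$ with the following property. Let $\gamma$ be the height of a saddle and $E$ a component of $\{W<\gamma\}$. On the set of points of $\{W<\gamma+\eps_0\}$ at distance greater than $\delta$ from the saddles of height $\gamma$, there is a locally constant function $h_E$ with values in $\{0,1\}$ such that:
\begin{enumerate}[label=\alph*)]
\item $h_E=\1_E$ where $W<\gamma$, and $h_E=0$ within distance $2\delta$ of the minima of height $\gamma$;
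\item if $S$ has height $\gamma$ and $\delta<\dist(y,S)<2\delta$, then $|t(y)|\geq t_0$, and $h_E(y)=\1_E(S^\pm)$ according to the sign of $t(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma$ be a critical value. Hypothesis \ref{MB} and the Palais--Smale condition give $\|\nabla W\|^2\geq c|W-\gamma|$ when $|W-\gamma|$ is small. The gradient flow stopped at level $\gamma$ therefore defines a deformation retraction $\mathsf r$ of $\{W<\gamma+\eps_0\}$ onto $\{W\leq\gamma\}$, which moves points by at most $C\sqrt{\eps_0}$.

Apply the Morse lemma in a tubular neighborhood of a critical manifold of height $\gamma$. There the set $\{W<\gamma\}$ is empty for a minimum, has two components for a saddle, and is connected in all other cases. Except for a minimum, it is dense in $\{W\leq\gamma\}$. So components merge only across saddles, and the first assertion follows by induction on the critical values.

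It also follows that $\1_{\overline E}$ is locally constant on $\{W\leq\gamma\}$ away from the saddles of height $\gamma$. We set $h_E=\1_{\overline E}\circ\mathsf r$. By \eqref{Wt}, the two sides of a saddle are distinguished by the sign of $t$, and $|t(y)|\geq c\delta$ in the situation of b) when $\eps_0$ is small. Then $t(\mathsf r(y))$ has the sign of $t(y)$, which proves b). Item a) is clear.
\end{proof}

\section{Local equilibrium measures}\label{local}

For a regular profile $\rho$, let $P_\rho$ be the product Bernoulli measure with parameters $\rho(x)$, and let $\nu_\rho$ be $P_\rho$ conditioned on $\Omega_N$. We write
\[
Y=Y_\rho=\sqrt n\,(\hat\eta-\rho).
\]
All estimates are uniform when $\rho$ ranges over a set of regular profiles which is compact in $H^s$. We denote by $\mathcal Y_\rho$ the standard gaussian vector of $(L^2_0,|\cdot|_\rho)$, which takes its values in $\HH_0$.

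Put $s'=s-d$. Riemann sums of functions in $H^{s'}$ converge at the rate $N^{-s'}=o(n^{-2})$, so we may replace them by integrals below.

We use two classical facts. The first is the local limit theorem for independent Bernoulli variables with parameters in a compact subset of $(0,1)$, see \cite{Pe}. It shows that a sum of $k$ such variables has point probabilities at most $C/\sqrt k$, and that
\begin{equation}\label{llt}
P_\rho(\Omega_N)=\big(1+o(1)\big)\Big(2\pi n\int\chi(\rho)\Big)^{-1/2}.
\end{equation}
The second is the diffusive spectral gap for such inhomogeneous measures, see \cite{Ca} and \cite[Section 5]{Qu}:
\begin{equation}\label{gap}
\Var_{\nu_\rho}(f)\leq C\nu_\rho(\Gamma f).
\end{equation}

\begin{lem}\label{basic}
\begin{enumerate}[label=\alph*)]
\item Let $Z=n^{-1/2}\sum_xZ_x$, where the $Z_x$ are uniformly bounded, centered under $P_\rho$, and depend on the sites within a fixed number of lattice steps from $x$. Then $Z$ is bounded in every $L^p(\nu_\rho)$, $p<\infty$. If the $Z_x$ are orthogonal under $P_\rho$, then $\nu_\rho(Z^2)\leq CP_\rho(Z^2)$ for large $N$, with $C$ independent of the $Z_x$. Moreover
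\[
\nu_\rho(\|Y\|>R)\leq C\e^{-cR^2}.
\]
\item If $\rho'=\rho+u/\sqrt n$ with $u$ bounded in $H^s\cap L^2_0$, then
\[
\frac{\nu_{\rho'}}{\nu_\rho}=\exp\Big(\Big\langle\frac u{\chi(\rho)},Y\Big\rangle-\frac12|u|_\rho^2+o(1)(1+\|Y\|)\Big).
\]
\item If $\rho\to\theta$ in $H^s$ as $N\to\infty$, the law of $Y_\rho$ under $\nu_\rho$ converges to that of $\mathcal Y_\theta$.
\item We have
\begin{multline*}
\frac\mu{\nu_\rho}=\Big(\int\chi(\rho)\Big)^{-1/2}\exp\Big(-nF(\rho)-\sqrt n\langle F'(\rho),Y\rangle\\
+\tfrac12U''(\rho)(Y,Y)+O(n^{-1/2}\|Y\|^3)+o(1)\Big).
\end{multline*}
\item For $\rho'$ as in \textup{b)}, $0\leq f\leq1$ and $R\geq1$,
\[
|\nu_{\rho'}(f)-\nu_\rho(f)|^2\leq C\nu_\rho(\Gamma f\,;\,\|Y\|\leq R)+C\e^{-cR^2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
By the local limit theorem, $\nu_\rho\leq CP_\rho$ on events which depend on at most $3n/4$ sites. Split the sums in a) according to two halves of the torus. The assertions reduce to the usual moment bounds under $P_\rho$ and to the bounded difference inequality. The tail bound also holds in $H^{-s'}$, so $Y$ is tight in $\HH$.

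Next, we have
\[
\log P_\rho(\eta)=n\int\big(\rho\log\rho+(1-\rho)\log(1-\rho)\big)+\sqrt n\Big\langle\log\frac\rho{1-\rho},Y\Big\rangle+o(1).
\]
Together with \eqref{llt} and Taylor's formula, this gives b) and d). Integrating b) against $\nu_\rho$ gives the limit of the Laplace transform of $Y$, which proves c).

By a) and b), $\nu_{\rho'}/\nu_\rho$ is bounded in $L^2(\nu_\rho)$. So the left side of e) is at most $C\Var_{\nu_\rho}(f)$. Apply \eqref{gap} to $f\psi$, where $\psi$ is a Lipschitz function of $\|Y\|/R$, equal to $1$ if $\|Y\|\leq R/4$ and to $0$ if $\|Y\|\geq R/2$. Since $\|\nabla_bY\|\leq C/(N\sqrt n)$, we have $\Gamma\psi\leq C\1_{\|Y\|\geq R/8}$. Item a) concludes the proof.
\end{proof}

The next two lemmas are a version, at fixed particle number, of Bolthausen's Laplace approximations \cite{Bo}.

\begin{lem}\label{ui}
Let $\theta$ be regular. Let $q$ be a bounded quadratic form on $\HH_0$ such that $q\leq(1-2\eps_1)|\cdot|_\theta^2$ on $L^2_0$, with $0<\eps_1<1/2$. There is $\delta_1>0$ such that
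\[
\nu_\rho\big(\e^{q(Y)/2}\,;\,\|Y\|\leq\delta_1\sqrt n\big)\leq C
\]
for $N$ large and $\rho$ close to $\theta$.
\end{lem}

\begin{proof}
We first reduce to a non negative form. Choose a basis of $L^2_0$ which is orthonormal for $|\cdot|_\theta$ and orthogonal in $\HH_0$. Let $\mathsf P$ be the projection on its first $k$ vectors. For $\eps>0$,
\[
q(u)\leq q(\mathsf Pu)+\eps\|\mathsf Pu\|^2+C_\eps\|u-\mathsf Pu\|^2 .
\]
Replace the sum of the first two terms by its positive part relative to $|\cdot|_\theta$. Taking $\eps$ small and then $k$ large, we obtain a bounded form $q_+\geq q$ with $0\leq q_+\leq(1-\eps_1)|\cdot|^2_\theta$.

Let $G$ be the centered gaussian function with covariance $q_+$, normalized by $\int\chi(\theta)G=0$. It belongs to $H^{s'}$ almost surely. Tilting its law by $\e^{\langle G,Y\rangle}$ shifts it by $O(\|Y\|)$ in $H^{s}$. For $\|Y\|\leq\delta_1\sqrt n$ and $N$ large, this gives
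\[
\e^{q_+(Y)/2}\leq2\,\mathbb E\big[\e^{\langle G,Y\rangle}\,;\,\|G\|_{H^{s'}}\leq C\delta_1\sqrt n\big].
\]
Fix such a $G$. The local limit bound for the tilted product measure, \eqref{llt} and Taylor's formula yield
\[
\nu_\rho(\e^{\langle G,Y\rangle})\leq CP_\rho(\e^{\langle G,Y\rangle})\leq C\exp\Big(\frac12\int\chi(\theta)G^2+\eps'\|G\|^2_{H^{s'}}\Big).
\]
Here $\eps'$ is as small as we like if $\delta_1$ is small, $N$ is large and $\rho$ is close to $\theta$. The form $\int\chi(\theta)G^2$ is dual to $|\cdot|_\theta^2$, so the covariance of $G$ has eigenvalues at most $1-\eps_1$ relative to it. The right side is thus integrable in $G$ for small $\eps'$.
\end{proof}

Let $M$ be a minimum or a saddle, of dimension $k$. Take a smooth, non negative, compactly supported radial function of integral one on $\R^k$. Let $\varphi_\theta(Y)$ be its value at $\Pi_\theta Y\in(T_\theta M,|\cdot|_\theta)$. If $k=0$ we take $\varphi_\theta=1$. For a small $\delta_0$, define
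\[
\mu_\theta=\e^{nF(M)}\varphi_\theta(Y_\theta)\,\1_{\|\hat\eta-\theta\|\leq\delta_0}\,\mu .
\]
We choose $\delta_0$ first and then $\delta\ll\delta_0$.

\begin{lem}\label{laplace}
On $\{\dist(\hat\eta,M)\leq2\delta\}$ we have
\begin{equation}\label{unity}
n^{k/2}\e^{-nF(M)}\int_M\mu_\theta\,\D\theta=\Big(1+O\big(\dist(\hat\eta,M)+n^{-1/2}\big)\Big)\mu .
\end{equation}
Uniformly in $\theta\in M$, the measure $\e^{-nt(\hat\eta)^2}\mu_\theta$ has a density with respect to $\nu_\theta$ which is bounded in $L^p(\nu_\theta)$ for some $p>1$. Its mass tends to $(2\pi)^{-k/2}D(\theta)^{-1/2}$. In particular,
\[
\mu(B_a)=\big(1+o(1)\big)w(a).
\]
\end{lem}

\begin{proof}
In a local orthonormal frame, the map $\theta\mapsto\Pi_\theta(\hat\eta-\theta)$ has differential $-\mathrm{Id}+O(\|\hat\eta-\theta\|)$. The integrand in \eqref{unity} is thus supported within $O(n^{-1/2})$ of $\theta(\hat\eta)$, and \eqref{unity} follows by a change of variables.

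Put $q_\theta=U''(\theta)-2\langle\ell_\theta,\cdot\rangle^2$. By Lemma \ref{basic} d), the density in question is
\[
\Big(\int\chi(\theta)\Big)^{-1/2}\varphi_\theta(Y)\,\e^{q_\theta(Y)/2+O(n^{-1/2}\|Y\|^3)+o(1)}\,\1_{\|Y\|\leq\delta_0\sqrt n}.
\]
We have $\varphi_\theta(Y)\leq C\e^{-|\Pi_\theta Y|_\theta^2}$, and the cubic error is at most $C\delta_0\|Y\|^2$. The form $\widetilde H_\theta+2|\Pi_\theta\cdot|^2_\theta$ is positive definite and is a compact perturbation of $|\cdot|_\theta^2$, so it is coercive. Lemma \ref{ui} and the compactness of $M$ give the $L^p$ bound, if $p-1$ and $\delta_0$ are small.

We can now pass to the limit with Lemma \ref{basic} c). Integrating first along $T_\theta M=\ker\widetilde H_\theta$, we find
\begin{equation}\label{gauss}
\mathbb E\big[\varphi_\theta(\mathcal Y_\theta)\e^{q_\theta(\mathcal Y_\theta)/2}\big]=(2\pi)^{-k/2}|{\det}'H_\theta|^{-1/2}.
\end{equation}
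The last assertion follows from \eqref{unity}. Indeed its error factor is bounded above and below, and tends to $1$ in $\nu_\theta$-probability.
\end{proof}

\section{Relaxation inside the wells}

For a function $f$ on $\Omega_N$, let $u_f(a)=\mu(f;B_a)/\mu(B_a)$. We show that a function of exponentially small energy is determined by these $n_0$ numbers. A subexponential loss is harmless here.

\begin{prop}\label{wells}
For every closed set $A\subset m+\HH_0$,
\begin{equation}\label{ld}
\limsup_{N\to\infty}\frac1n\log\mu(\hat\eta\in A)\leq-\inf_AF .
\end{equation}
For every $\eps>0$ and $N$ large, there is a partition of $\Omega_N$ into sets $\Omega^a\supset B_a$ such that $\mu(\Omega^a)=(1+o(1))w(a)$ and, for all $f$,
\begin{equation}\label{poincare}
\sum_a\mu\big((f-u_f(a))^2\,;\,\Omega^a\big)\leq\e^{\eps n}\EE(f).
\end{equation}
\end{prop}

\begin{proof}
We may suppose that $\eps$ is small, and it is enough to obtain $\e^{C\eps n}$ in \eqref{poincare}.

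Divide $\T_N$ into $I^d$ boxes of almost equal sides, with $I=I(\eps)$ large. A \emph{cell} is the set of configurations with a prescribed number of particles in each box. It corresponds to a profile $\rho\in\PP$ which is constant on each box, and $\|\hat\eta-\rho\|\leq C/I$ on the cell. By Stirling's formula,
\begin{equation}\label{cell}
\mu(\eta)=\frac{\e^{-nF(\rho)+O(\eps n)}}{\#\,\text{cell}} .
\end{equation}
There are at most $(n+1)^{I^d}$ cells. As $F$ is lower semicontinuous and $\PP$ is compact, \eqref{ld} follows.

The uniform measure on a cell is a product of uniform measures on boxes. It satisfies a Poincar\'e inequality with a constant polynomial in $n$. Call two cells \emph{adjacent} if a jump across some bond $b$ leads from one to the other. The map $\eta\mapsto\eta^b$ then matches subsets of the two cells, each of relative size at least $n^{-2}$. Hence the squared difference of the two uniform averages of $f$ is at most a polynomial in $n$ times the sum of the two uniform averages of $\Gamma f$.

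Fix a point $\theta_a$ in each minimum $a$, and a cell obtained by rounding its box averages. Let $\bar f_a$ be the uniform average of $f$ on this reference cell.

Consider any cell, with profile $\rho$. Assign it to a minimum $a$ in the component of $\{W<W(\rho)+\eps\}$ containing $\rho$. If $\rho$ is within $2\delta$ of a minimum, we choose that minimum, as we may. By Lemma \ref{W}, a path in $\{F<F(\rho)+\eps\}$ joins $\rho$ to $\theta_a$. Average this path over the boxes. This does not increase the entropy term, and it changes $U$ by $O(1/I)$. Then round the particle numbers, keeping their total. Two cells whose particle numbers differ by a bounded amount are joined by a bounded number of adjacent cells. We thus obtain a chain of adjacent cells which ends at the reference cell of $a$, and along which $F\leq F(\rho)+C\eps$. After removing loops, it has polynomial length. By \eqref{cell} and the preceding inequalities,
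\[
\mu\big((f-\bar f_a)^2\,;\,\text{cell}\big)\leq\e^{C\eps n}\EE(f).
\]
Let $\Omega^a$ be the union of the cells assigned to $a$. It contains $B_a$. Summing over the cells gives \eqref{poincare} with $\bar f_a$ in place of $u_f(a)$.

We have $W\geq F(a)+c\delta^2$ on $\{\dist(\cdot,a)=\delta/2\}$. So a cell assigned to $a$ is either contained in $B_a$ or satisfies $F(\rho)\geq W(\rho)\geq F(a)+c\delta^2-\eps$. By \eqref{cell} and Lemma \ref{laplace}, $\mu(\Omega^a)=(1+o(1))w(a)$. Finally, Jensen's inequality on $B_a$ allows us to replace $\bar f_a$ by $u_f(a)$.
\end{proof}

\section{Gaussian quasimodes}

Let $S$ be a saddle. Fix $\eps>0$ and take $g$ as in Theorem \ref{homog} ii). Let $\vartheta\in C_c^\infty((-1,1),[0,1])$ be even and equal to $1$ near $0$, and set
\[
\Phi(z)=A_n^{-1}\int_{-\infty}^z\vartheta\Big(\frac{z'}{t_0\sqrt n}\Big)\e^{-z'^2/2}\,\D z',
\]
where $A_n\to\sqrt{2\pi}$ is chosen so that $\Phi(+\infty)=1$. The corrector at $\theta\in S$ is
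\[
\mathcal C_\theta(\eta)=\frac1{N\sqrt n}\sum_x\nabla\ell_\theta(x)\cdot\big(\tau_xg(\eta)-P_\theta(\tau_xg)\big).
\]
For $\hat\eta$ near $S$ we define
\[
G_S(\eta)=\Phi(z)+\Phi'(z)\,\mathcal C_{\theta(\hat\eta)}(\eta),\qquad z=\sqrt n\,t(\hat\eta).
\]
This function is $O(\sqrt n)$. It equals $1$ where $t\geq t_0$ and $0$ where $t\leq-t_0$. The corrector is typically of size $1/N$, but its discrete gradient is of the same order as that of $z$.

\begin{lem}\label{energy}
For $N$ large,
\[
\mu\big(\Gamma G_S\,;\,\dist(\hat\eta,S)\leq2\delta\big)\leq(1+C\eps)\kappa(S).
\]
\end{lem}

\begin{proof}
Fix $\theta\in S$ and work on the support of $\mu_\theta$. There $\theta(\hat\eta)-\theta$ and $t'(\hat\eta)-\ell_\theta$ are $O(\|Y\|/\sqrt n)$. The derivative of $\mathcal C_\theta$ with respect to $\theta$ is $O(\sqrt n/N)$, and $\nabla_b\theta(\hat\eta)=O(1/(nN))$. Also $|z\nabla_bz|\leq C/N$, so a jump changes $\e^{-z^2/2}$ by a bounded factor. For $b=(x,x+e_i/N)$, Taylor's formula therefore gives
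\[
N\sqrt n\,\nabla_bG_S=\Phi'(z)X_b+O\big(\e^{-z^2/2}\mathcal R\big),
\]
where
\begin{gather*}
X_b=\partial_i\ell_\theta(x)\,\xi_b+\nabla\ell_\theta(x)\cdot\nabla_b\sum_y\tau_yg,\\
\mathcal R=(1+\|Y\|)^3\big(N^{-1}+n^{-1/2}+|\mathcal C_\theta|\big).
\end{gather*}
By Lemma \ref{basic} a), $\mathcal R\to0$ in every $L^p(\nu_\theta)$ with $p<\infty$.

The variable $(2n)^{-1}\sum_bc_bX_b^2$ is bounded. By the same lemma and the choice of $g$, it converges in $\nu_\theta$-probability to a constant which is at most
\[
\int\nabla\ell_\theta\cdot\sigma(\theta)\nabla\ell_\theta+\eps\int|\nabla\ell_\theta|^2\leq(1+C\eps)\lambda(\theta).
\]
Here we used \eqref{mode}. Since $\Phi'(z)^2\leq A_n^{-2}\e^{-nt^2}$, Lemma \ref{laplace} and H\"older's inequality give
\[
\mu_\theta(\Gamma G_S)\leq\big(1+C\eps+o(1)\big)\frac{\lambda(\theta)}{2\pi}(2\pi)^{-k/2}D(\theta)^{-1/2},\qquad k=\dim S .
\]
The same bound holds after inserting the error factor of \eqref{unity}. Integration over $S$ proves the lemma.
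\end{proof}

Let $\gamma$ be the height of a saddle and $E$ a component of $\{W<\gamma\}$. Take a smooth function $\zeta$ with values in $[0,1]$, equal to $1$ below $\gamma+\eps_0/3$ and to $0$ above $\gamma+2\eps_0/3$. If $\dist(\hat\eta,S)\leq3\delta/2$ for a saddle $S$ of height $\gamma$, we set
\[
f_E=\zeta(W(\hat\eta))\big(\1_E(S^-)+(\Delta_S\1_E)\,G_S\big).
\]
Elsewhere we set $f_E=\zeta(W(\hat\eta))h_E(\hat\eta)$. By Lemma \ref{label}, the two expressions agree when $\delta<\dist(\hat\eta,S)<2\delta$, and $f_E=\1_E(a)$ on $B_a$ for every minimum $a$. Moreover
\begin{equation}\label{gradf}
\nabla_bf_E=\sum_{F(S)=\gamma}(\Delta_S\1_E)\,\1_{\dist(\hat\eta,S)\leq2\delta}\,\zeta(W(\hat\eta))\,\nabla_bG_S+r_b .
\end{equation}
The remainder $r_b$ comes from $\nabla_b\zeta(W(\hat\eta))$. It is polynomially bounded and supported in $\{W\geq\gamma+\eps_0/4\}$. Since $F\geq W$, \eqref{ld} gives
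\begin{equation}\label{rem}
N^2\sum_b\mu(r_b^2)=O\big(\e^{-n(\gamma+\eps_0/5)}\big).
\end{equation}

\begin{prop}\label{upper}
For each $\eps>0$ and $N$ large, there is a linear map $u\mapsto f_u$ such that $f_u=u(a)$ on each $B_a$ and $\EE(f_u)\leq(1+C\eps)\QQ(u)$.
\end{prop}

\begin{proof}
Let $\gamma_1<\dots<\gamma_p$ be the heights of the saddles, and put $\gamma_{p+1}=+\infty$. Order the minima arbitrarily. Let $a_j$ be the first minimum in the component of $a$ in the graph formed by the saddles of height less than $\gamma_j$. Then $a_1=a$, and $a_{p+1}=a_*$ does not depend on $a$. Put
\[
u_j(a)=u(a_j)-u(a_{j+1}).
\]
This vanishes if $F(a)\geq\gamma_j$. By Lemma \ref{label}, it takes a constant value $u_j(E)$ on the minima in each component $E$ of $\{W<\gamma_j\}$. Define
\[
f_u=u(a_*)+\sum_{j=1}^p\sum_Eu_j(E)f_E ,
\]
where $E$ runs over these components. The sum telescopes to $u(a)$ on $B_a$.

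The minima $a_j$ and $a_{j+1}$ are joined by saddles of height at most $\gamma_j$. Hence $u_j(E)^2\leq C\e^{n\gamma_j}\QQ(u)$, and by \eqref{rem} the remainders have energy $o(\QQ(u))$.

If $F(S)=\gamma_j$, then $S^+$ and $S^-$ have the same representative at level $j+1$. So $\Delta_Su_j-\Delta_Su$ is a sum of increments of $u$ along saddles of height less than $\gamma_j$. Consequently
\[
\kappa(S)(\Delta_Su_j-\Delta_Su)^2=o(\QQ(u)).
\]
The main terms of \eqref{gradf} associated with different saddles have disjoint supports. Lemma \ref{energy} now gives the result.
\end{proof}

\section{Interaction between two wells}

We now prove the matching lower bound, for an arbitrary function.

\begin{prop}\label{lower}
Let $S$ be a saddle and $\eps>0$. For $N$ large and all $f$,
\[
\mu\big(\Gamma f\,;\,\dist(\hat\eta,S)\leq\delta\big)+\eps\,\EE(f)\geq(1-\eps)\,\kappa(S)\,(\Delta_Su_f)^2 .
\]
\end{prop}

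Write $\gamma=F(S)$ and $k=\dim S$. We may assume that $u_f(S^-)=0$, $u_f(S^+)=1$ and $\EE(f)\leq\kappa(S)/\eps$. It suffices to show that every such sequence $f=f_N$ satisfies
\begin{equation}\label{goal}
\liminf_{N\to\infty}\kappa(S)^{-1}\mu\big(\Gamma f\,;\,\dist(\hat\eta,S)\leq\delta\big)\geq1 .
\end{equation}
For $a=S^\pm$ we have $F(a)<\gamma$. Proposition \ref{wells} shows that $\mu((f-u_f(a))^2;B_a)/w(a)$ is exponentially small. We now replace $f$ by its truncation to $[0,1]$, which does not increase $\Gamma f$. By Lemma \ref{basic} a) and d),
\begin{equation}\label{ends}
\nu_{\theta_-}(f)\to0,\qquad\nu_{\theta_+}(f)\to1
\end{equation}
for fixed $\theta_\pm\in S^\pm$.

For $\theta\in S$ and $R\geq1$, define the local energy
\[
e_\theta(R)=\e^{n\gamma}\mu(\Gamma f\,;\,\|Y_\theta\|\leq R).
\]
For a given $\eta$, the set of $\theta\in S$ such that $\|Y_\theta\|\leq R$ has volume at most $CR^kn^{-k/2}$. Hence
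\begin{equation}\label{fubini}
\int_Se_\theta(R)\,\D\theta\leq CR^k .
\end{equation}
We denote by $\nu_{\theta,r}$ the local equilibrium measure with profile
\[
\rho_{\theta,r}=\theta+rv_\theta/\sqrt n .
\]

\subsection{Descent to the minima}

\begin{lem}\label{descent}
As the integer $R_0$ tends to infinity,
\[
\limsup_{N\to\infty}\int_S\big(\nu_{\theta,-R_0}(f)+\nu_{\theta,R_0}(1-f)\big)\D\theta\longrightarrow0 .
\]
\end{lem}

\begin{proof}
We treat the positive side. Since $H_\theta(v_\theta)=-1$, there is $r_0>0$ such that for $1\leq r\leq r_0\sqrt n$,
\[
nF(\rho_{\theta,r})\leq n\gamma-r^2/4,\qquad \sqrt n\,|\langle F'(\rho_{\theta,r}),Y\rangle|\leq Cr\|Y\|\quad(Y\in\HH_0).
\]
By Lemma \ref{basic} d), $\nu_{\theta,r}\leq C\e^{n\gamma-r^2/8}\mu$ on the set where $\|Y_{\rho_{\theta,r}}\|\leq\sqrt r$. Lemma \ref{basic} e) with $R=\sqrt r$ gives
\[
|\nu_{\theta,r+1}(f)-\nu_{\theta,r}(f)|\leq C\e^{-r^2/16}e_\theta(Cr)^{1/2}+C\e^{-cr}.
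\]
Sum over the integers $R_0\leq r<\lfloor r_0\sqrt n\rfloor$ and integrate over $S$. By \eqref{fubini}, the result tends to $0$ as $R_0\to\infty$, uniformly in $N$.

It remains to go from $\rho_{\theta,\lfloor r_0\sqrt n\rfloor}$ to $\theta_+$. We first move to $\theta+r_0v_\theta$, then move $\theta$ to a fixed point of $S$, and finally follow a fixed path given by Lemma \ref{W}. These paths have bounded length in $H^s$. They stay in a compact set of regular profiles on which $F\leq\gamma-c$. Cut them into $O(\sqrt n)$ steps of length $O(n^{-1/2})$, and apply Lemma \ref{basic} e) with $R=n^{1/4}$. On $\{\|Y_\rho\|\leq n^{1/4}\}$ we have $\nu_\rho\leq\e^{n(\gamma-c/2)}\mu$, while $\EE(f)\leq Cn^{k/2}\e^{-n\gamma}$. So $\nu_\rho(f)$ changes by $o(1)$ in total. We conclude by \eqref{ends}.
\end{proof}

\subsection{Transport across the saddle}

Fix $R_0$. In this subsection $|r|\leq R_0$, and we write $\rho=\rho_{\theta,r}$, $\nu=\nu_{\theta,r}$ and $Y=Y_\rho=Y_\theta-rv_\theta$. By \eqref{mode}, the current $j=\lambda(\theta)^{-1}\sigma(\theta)\nabla\ell_\theta$ satisfies
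\begin{equation}\label{current}
-\dv j=v_\theta,\qquad\int j\cdot\sigma(\theta)^{-1}j=\lambda(\theta)^{-1}.
\end{equation}
Its microscopic counterpart is the operator
\[
\VV G=\frac N{\sqrt n}\sum_{b=(x,y)}j_b\,\omega_b\,\nabla_bG,\qquad\omega_b=\frac{\eta_x(1-\eta_y)}{\rho(x)(1-\rho(y))}.
\]
Let $\psi=\psi(Y)$ be a non negative function on $\HH_0$ with bounded support and two bounded derivatives. Fix $R_1$ such that the $1$-neighborhood of its support is contained in $\{\|Y_\theta\|\leq R_1\}$ for all $\theta$ and $r$. We write $e_\theta=e_\theta(R_1)$. By Lemma \ref{basic} b) and d),
\[
\nu(\Gamma f\,;\,\|Y_\theta\|\leq R_1)\leq Ce_\theta,\qquad \nu\big(\Gamma(f\psi)\big)\leq C(1+e_\theta).
\]

In the next two proofs we pack $\T_N$ with disjoint cubes $Q$ of $L^d$ sites. For large $N$, only $O(n/L)$ bonds are not contained in one of them. We denote by $\rho_Q$ the particle density in $Q$ and by $x_Q$ a site of $Q$. We let $N\to\infty$ first and then $L\to\infty$. All errors are uniform in $\theta$, $r$ and $0\leq f\leq1$.

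\begin{lem}\label{transport}
We have
\[
\frac{\D}{\D r}\,\nu\big(f\psi(Y)\big)=\nu(\psi\,\VV f)+o(1)(1+e_\theta).
\]
\end{lem}

\begin{proof}
Put $\bar\eta_x=\eta_x-\rho(x)$, $\chi_x=\chi(\rho(x))$ and $Z=n^{-1/2}\sum_xv_\theta(x)\bar\eta_x/\chi_x$. Direct differentiation gives
\begin{equation}\label{deriv}
\frac{\D}{\D r}\,\nu(f\psi)=\nu\big(f\psi\,(Z-\nu(Z))\big)-\nu\big(f\,\psi'(Y)v_\theta\big).
\end{equation}
By Lemma \ref{basic} a) and c), $\nu(Z)\to0$.

For any $G$, the change of variables $\eta\mapsto\eta^b$ shows that $\nu(\omega_b\nabla_bG)$ is the expectation of $G$ times
\[
\frac{\eta_y(1-\eta_x)}{\rho(y)(1-\rho(x))}-\omega_b=\frac{\bar\eta_y}{\chi_y}-\frac{\bar\eta_x}{\chi_x}+\frac{\rho(y)-\rho(x)}{\chi_x\chi_y}\,\bar\eta_x\bar\eta_y .
\]
Take $G=f\psi$, sum by parts, and use \eqref{current} and Lemma \ref{basic} a). We get
\begin{equation}\label{ibp}
\nu(\VV G)=\nu(GZ)+\nu(G\,\Xi)+o(1),\qquad\Xi=\frac1{\sqrt n}\sum_b\beta_b\,\bar\eta_x\bar\eta_y,
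\end{equation}
where the coefficients $\beta_b=Nj_b(\rho(y)-\rho(x))/(\chi_x\chi_y)$ are bounded.

We show that $\nu(G\,\Xi)$ is negligible. This is a static form of the Boltzmann--Gibbs principle of \cite{BR}. The terms of $\Xi$ are orthogonal under $P_\rho$. So the bonds which lie in no cube contribute $O(L^{-1/2})$ in $L^2(\nu)$. Let $\Xi_Q=\sum_{b\subset Q}\beta_b\bar\eta_x\bar\eta_y$, and let $\overline\Xi_Q$ be its $P_\rho$-expectation given $\rho_Q$. This conditional law is uniform up to a factor $1+O_L(N^{-1})$. Hence, for large $N$,
\[
|\overline\Xi_Q|\leq C\big(1+|Q|(\rho_Q-\rho(x_Q))^2\big),\qquad P_\rho\big(\overline\Xi_Q^{\,2}\big)\leq C .
\]
The $\overline\Xi_Q$ are independent and centered under $P_\rho$. Thus $n^{-1/2}\sum_Q\overline\Xi_Q$ is $O(L^{-d/2})$ in $L^2(\nu)$. Finally, $\Xi_Q-\overline\Xi_Q$ has $\nu$-mean zero given the configuration outside $Q$. Since the jumps inside $Q$ connect all configurations with the same number of particles,
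\begin{align*}
\frac1{\sqrt n}\sum_Q\big|\nu\big(G(\Xi_Q-\overline\Xi_Q)\big)\big|&\leq\frac{C_L}{\sqrt n}\sum_b\nu(|\nabla_bG|)\\
&\leq\frac{C_L}N\,\nu(\Gamma G)^{1/2}.
\end{align*}
Altogether, $\nu(G\,\Xi)=o(1)(1+e_\theta)$.

The discrete product rule gives
\[
\nu(\VV G)=\nu(\psi\VV f)+\nu(f\VV\psi)+o(1)(1+e_\theta),
\]
because the cross term is at most $Cn^{-1}\sum_b|\nabla_bf|\,\1_{\|Y_\theta\|\leq R_1}$. By Taylor's formula,
\[
\VV\psi=\psi'(Y)\Big(\frac1n\sum_bj_b\,\omega_b\,N(\delta_y-\delta_x)\Big)+o(1).
\]
Since $P_\rho(\omega_b)=1$, Lemma \ref{basic} a) shows that the vector in parentheses tends in probability to $-\dv j=v_\theta$ against each smooth test function. It is bounded in $H^{-s'}$, so it converges in $L^2(\nu;\HH)$. Comparing \eqref{deriv} and \eqref{ibp} proves the lemma.
\end{proof}

\begin{lem}\label{dual}
Let $\varpi(Y)=\exp\big(\frac12(\langle\ell_\theta,Y\rangle+r)^2\big)$. For bounded $\alpha\in\R$,
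\[
2\alpha\,\nu(\psi\VV f)\leq\nu(\psi\varpi\,\Gamma f)+\frac{\alpha^2}{\lambda(\theta)}\,\nu(\psi/\varpi)+o(1)(1+e_\theta).
\]
\end{lem}

\begin{proof}
Put $\tilde f=N\sqrt n\,f$. Then
\[
2\alpha\psi\VV f-\psi\varpi\,\Gamma f=\frac{\psi\varpi}n\sum_b\Big(\frac{2\alpha}\varpi j_b\omega_b\nabla_b\tilde f-\frac{c_b}2(\nabla_b\tilde f)^2\Big).
\]
Each bond contributes at most $C/n$. So the bonds which lie in no cube contribute at most $C/L$.

For a cube $Q$, condition on the configuration outside $Q$. We replace the conditional law by the uniform one, and we replace $\psi$, $\varpi$, $j$ and $\rho$ by constants. Each of these quantities changes by $O_L(N^{-1})$. After summation over the cubes, the error is therefore $O_L(N^{-1})(1+e_\theta)$.

Under the uniform law, $\eta_x(1-\eta_y)\nabla_b\tilde f$ and $\frac12\xi_b\nabla_b\tilde f$ have the same expectation. We can thus apply Theorem \ref{homog} iii) with
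\[
q=\frac{\alpha\,j(x_Q)}{\varpi\,\chi(\rho(x_Q))}.
\]
On the event $|\rho_Q-\rho(x_Q)|\leq L^{-d/4}$, the contribution of $Q$ is at most
\[
\frac{|Q|}n\Big(\alpha^2\frac\psi\varpi\,j(x_Q)\cdot\sigma(\rho(x_Q))^{-1}j(x_Q)+\eps_L\Big),
\]
where $\eps_L\to0$ as $L\to\infty$. The complementary event has $\nu$-probability $O(L^{-d/2})$, and on it the contribution is at most $C|Q|/n$. We sum over the cubes and use \eqref{current}.
\end{proof}

\subsection{Proof of Proposition \ref{lower}}

Take a non negative $\beta\in C_c^\infty(\R)$ of integral one, and a large $B$. Writing $z=\langle\ell_\theta,Y\rangle$, we choose
\[
\psi(Y)=\e^{U''(\theta)(Y,Y)/2-z^2/2}\,\beta(z)\,\varphi_\theta(Y)\,\vartheta\big(\|Y-zv_\theta\|/B\big).
\]
The bounds required of $\psi$ hold uniformly in $\theta$. Let $Z_{\theta,B}=\mathbb E\,\psi(\mathcal Y_\theta)$.

Consider the finite measure whose mass is \eqref{gauss}. After normalization, $z$ is a standard gaussian variable under it. This follows from the Cameron--Martin formula for translations along $v_\theta$, from \eqref{split} and from $\Pi_\theta v_\theta=0$. Hence
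\begin{equation}\label{ZB}
\lim_{B\to\infty}Z_{\theta,B}=(2\pi)^{-(k+1)/2}|{\det}'H_\theta|^{-1/2}.
\end{equation}

Set $A_\theta(r)=\nu_{\theta,r}\big(f\,\psi(Y_\theta-rv_\theta)\big)$. By Lemma \ref{basic} c) and Lemma \ref{descent},
\begin{equation}\label{jump}
\lim_{R_0\to\infty}\limsup_{N\to\infty}\int_S\big|A_\theta(R_0)-A_\theta(-R_0)-Z_{\theta,B}\big|\,\D\theta=0 .
\end{equation}

We now integrate the two main terms of Lemma \ref{dual} over $|r|\leq R_0$. For the second one, Lemma \ref{basic} c) gives
\[
\int_{-R_0}^{R_0}\nu_{\theta,r}(\psi/\varpi)\,\D r\leq\sqrt{2\pi}\,Z_{\theta,B}+o(1).
\]
For the first one, let $\bar z=\langle\ell_\theta,Y_\theta\rangle$. By Lemma \ref{basic} b), the exponent in the density of $\psi\varpi\,\nu_{\theta,r}$ with respect to $\nu_\theta$ is, up to $o(1)$,
\[
\frac12U''(\theta)(Y_\theta-rv_\theta,Y_\theta-rv_\theta)-\frac{(\bar z-r)^2}2+\frac{\bar z^2}2+r\Big\langle\frac{v_\theta}{\chi(\theta)},Y_\theta\Big\rangle-\frac{r^2}2|v_\theta|^2_\theta .
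\]
By \eqref{mode} this equals $\frac12U''(\theta)(Y_\theta,Y_\theta)$, which does not depend on $r$. The remaining factor is at most $\beta(\bar z-r)\varphi_\theta(Y_\theta)\1_{\|Y_\theta\|\leq R_1}$. Using $\int\beta=1$ and Lemma \ref{basic} d), we obtain
\[
\int_{-R_0}^{R_0}\nu_{\theta,r}(\psi\varpi\,\Gamma f)\,\D r\leq\Big(\int\chi(\theta)\Big)^{1/2}\mu_\theta(\Gamma f\,;\,\|Y_\theta\|\leq R_1)+o(1)e_\theta .
\]

Take $\alpha=\lambda(\theta)/\sqrt{2\pi}$. Lemmas \ref{transport} and \ref{dual} yield
\begin{multline*}
\Big(\int\chi(\theta)\Big)^{1/2}\mu_\theta(\Gamma f\,;\,\|Y_\theta\|\leq R_1)\\
\geq\frac{\lambda(\theta)}{\sqrt{2\pi}}\Big(2\big(A_\theta(R_0)-A_\theta(-R_0)\big)-Z_{\theta,B}\Big)-o(1)(1+e_\theta).
\end{multline*}
Divide by $(\int\chi(\theta))^{1/2}$ and integrate over $S$. The error is controlled by \eqref{fubini}. The configurations on the left lie within $R_1/\sqrt n$ of $S$, so the factor in \eqref{unity} is $1+o(1)$. Letting $N\to\infty$ and then $R_0\to\infty$, we get from \eqref{jump}
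\begin{multline*}
\liminf_{N\to\infty}n^{-k/2}\e^{n\gamma}\mu\big(\Gamma f\,;\,\dist(\hat\eta,S)\leq\delta\big)\\
\geq\int_S\frac{\lambda(\theta)}{\sqrt{2\pi}}\,Z_{\theta,B}\Big(\int\chi(\theta)\Big)^{-1/2}\D\theta .
\end{multline*}
As $B\to\infty$, \eqref{ZB} and Fatou's lemma give \eqref{goal}.\qed

\section{Small eigenvalues and transition times}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{laplace}, the functions of Proposition \ref{upper} satisfy
\[
\mu(f_u^2)\geq\big(1-o(1)\big)\sum_aw(a)u(a)^2 .
\]
As $\eps$ is arbitrary, the min-max principle gives $\Lambda_j\leq(1+o(1))\widehat\Lambda_j$ for $j\leq n_0$. These numbers are exponentially small, because $F(S^\pm)<F(S)$ for every saddle.

Conversely, let $f$ belong to the span of the first $j\leq n_0$ eigenfunctions. Then $\EE(f)\leq\e^{-cn}\mu(f^2)$. Proposition \ref{wells} with $\eps<c$ gives
\[
\mu(f^2)=\big(1+o(1)\big)\sum_aw(a)u_f(a)^2 .
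\]
In particular $f\mapsto u_f$ is injective on this space. The $\delta$-neighborhoods of the saddles are disjoint, so summing Proposition \ref{lower} over $S$ gives
\begin{equation}\label{allf}
\QQ(u_f)\leq\big(1+o(1)\big)\EE(f),
\end{equation}
uniformly over all functions $f$ on $\Omega_N$. By the min-max principle, $\widehat\Lambda_j\leq(1+o(1))\Lambda_j$.

Finally, on the subspace $\{u_f=0\}$, which has codimension $n_0$, \eqref{poincare} reads $\mu(f^2)\leq\e^{\eps n}\EE(f)$. This proves the bound on $\Lambda_{n_0+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exit}]
Let $O=\{\eta\,;\,\dist(\hat\eta,K_a)>\delta\}$. It contains $B_a$. The infimum of $F$ on the closed set $\{\dist(\cdot,K_a\cup a)\geq\delta\}$ is greater than $F(a)$. So \eqref{ld} gives
\begin{equation}\label{massO}
\mu(O\setminus B_a)=o(w(a)).
\end{equation}
Let $\mathcal L^O$ be the generator killed outside $O$, and let $\Lambda$ be the lowest eigenvalue of $-\mathcal L^O$.

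Let $\gamma$ be the height of the saddles in $\mathcal S(a)$, and let $E$ be the component of $\{W<\gamma\}$ containing $a$. By Lemma \ref{label}, $a$ is the only minimum in $E$. Hence $W>F(a)$ on $E\setminus a$, and $E\cap K_a=\emptyset$. For small $\delta$, the quasimode $f_E$ therefore vanishes outside $O$. It equals $1$ on $B_a$. Lemma \ref{energy}, \eqref{gradf} and \eqref{rem} give $\Lambda\leq(1+o(1))R_a$.

Let $\phi\geq0$ be an eigenfunction associated with $\Lambda$, extended by zero and normalized by $\mu(\phi^2)=w(a)$. We have $u_\phi(a')=0$ for $a'\neq a$, and $\Lambda$ is exponentially small. Proposition \ref{wells} shows that $u_\phi(a)\to1$ and that
\[
\mu\big((\phi-\1_{B_a})^2\big)=o(w(a)).
\]
Then \eqref{allf} gives $\Lambda\geq(1-o(1))R_a$.

By \eqref{massO}, both $\1_{B_a}$ and $\1_O$ are within $o(w(a)^{1/2})$ of $\phi$ in $L^2(\mu)$. The operator $\e^{t\mathcal L^O}$ has norm $\e^{-\Lambda t}$. Consequently
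\[
\mathbb P(T_a>t)=\frac{\mu\big(\1_{B_a}\,\e^{t\mathcal L^O}\1_O\big)}{\mu(B_a)}=\big(1+o(1)\big)\e^{-\Lambda t},
\]
uniformly in $t\geq0$. Both assertions follow.
\end{proof}

\begin{thebibliography}{BEGK}

\bibitem[AG]{AG} A. Asselah and G. Giacomin, \emph{Metastability for the exclusion process with mean-field interaction}, J. Stat. Phys. \textbf{93} (1998).

\bibitem[BM]{BM} K. Bashiri and G. Menz, \emph{Metastability in a continuous mean-field model at low temperature and strong interaction}, arXiv:1910.11828.

\bibitem[BD]{BD} N. Berglund and S. Dutercq, \emph{Interface dynamics of a metastable mass-conserving spatially extended diffusion}, J. Stat. Phys. \textbf{162} (2016).

\bibitem[Be]{Be} C. Bernardin, \emph{Regularity of the diffusion coefficient for lattice gas reversible under Bernoulli measures}, Stochastic Process. Appl. \textbf{101} (2002).

\bibitem[BBI]{BBI} A. Bianchi, A. Bovier and D. Ioffe, \emph{Sharp asymptotics for metastability in the random field Curie--Weiss model}, Electron. J. Probab. \textbf{14} (2009).

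\bibitem[Bo]{Bo} E. Bolthausen, \emph{Laplace approximations for sums of independent random vectors, I and II}, Probab. Theory Related Fields \textbf{72} (1986) and \textbf{76} (1987).

\bibitem[BLM]{BLM} J.-F. Bony, D. Le Peutrec and L. Michel, \emph{Eyring--Kramers law for Fokker--Planck type differential operators}, J. Eur. Math. Soc.

\bibitem[BEGK]{BEGK} A. Bovier, M. Eckhoff, V. Gayrard and M. Klein, \emph{Metastability in reversible diffusion processes I}, J. Eur. Math. Soc. \textbf{6} (2004).

\bibitem[BHN]{BHN} A. Bovier, F. den Hollander and F. R. Nardi, \emph{Sharp asymptotics for Kawasaki dynamics on a finite box with open boundary}, Probab. Theory Related Fields \textbf{135} (2006).

\bibitem[BHS]{BHS} A. Bovier, F. den Hollander and C. Spitoni, \emph{Homogeneous nucleation for Glauber and Kawasaki dynamics in large volumes at low temperatures}, Ann. Probab. \textbf{38} (2010).

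\bibitem[BR]{BR} T. Brox and H. Rost, \emph{Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities}, Ann. Probab. \textbf{12} (1984).

\bibitem[Ca]{Ca} P. Caputo, \emph{Spectral gap inequalities in product spaces with conservation laws}, Adv. Stud. Pure Math. \textbf{39} (2004).

\bibitem[Ch]{Ch} K.-C. Chang, \emph{Infinite dimensional Morse theory and multiple solution problems}, Birkh\"auser, 1993.

\bibitem[FGW]{FGW} T. Funaki, C. Gu and H. Wang, \emph{Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process}, arXiv:2404.12234.

\bibitem[FUY]{FUY} T. Funaki, K. Uchiyama and H.-T. Yau, \emph{Hydrodynamic limit for lattice gas reversible under Bernoulli measures}, IMA Vol. Math. Appl. \textbf{77} (1996), 1--40.

\bibitem[GL]{GL} G. Giacomin and J. L. Lebowitz, \emph{Phase segregation dynamics in particle systems with long range interactions I}, J. Stat. Phys. \textbf{87} (1997).

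\bibitem[GLM]{GLM} G. Giacomin, J. L. Lebowitz and R. Marra, \emph{Macroscopic evolution of particle systems with short- and long-range interactions}, Nonlinearity \textbf{13} (2000).

\bibitem[La]{La} J. S. Langer, \emph{Statistical theory of the decay of metastable states}, Ann. Physics \textbf{54} (1969).

\bibitem[LM]{LM} D. Le Peutrec and L. Michel, \emph{Sharp spectral asymptotics for nonreversible metastable diffusion processes}, Probab. Math. Phys. \textbf{1} (2020).

\bibitem[LSG]{LSG} J. Liu, J. E. Sprittles and T. Grafke, \emph{Mean first passage times and Eyring--Kramers formula for fluctuating hydrodynamics}, arXiv:2405.13490.

\bibitem[Mi]{Mi} L. Michel, \emph{About small eigenvalues of the Witten Laplacian}, Pure Appl. Anal. \textbf{1} (2019).

\bibitem[No]{No} T. Normand, \emph{Spectral analysis of a semiclassical random walk associated to a general confining potential}, arXiv preprint, 2024.

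\bibitem[PL]{PL} O. Penrose and J. L. Lebowitz, \emph{Rigorous treatment of metastable states in the van der Waals--Maxwell theory}, J. Stat. Phys. \textbf{3} (1971).

\bibitem[Pe]{Pe} V. V. Petrov, \emph{Sums of independent random variables}, Springer, 1975.

\bibitem[Qu]{Qu} J. Quastel, \emph{Bulk diffusion in a system with site disorder}, Ann. Probab. \textbf{34} (2006), 1990--2036.

\bibitem[Va]{Va} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, Pitman Res. Notes Math. Ser. \textbf{283} (1993).

\end{thebibliography}

\end{document}
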